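\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\numberwithin{equation}{section}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\NN{\mathbb{N}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\TT{\mathbb{T}}
\newcommand\bA{\mathbb{A}}
\newcommand\bfk{{\mathbf k}}
\newcommand\eps{\varepsilon}
\newcommand\wt{\widetilde}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\Nv{\NN[v^{\pm 1}]}

\begin{document}

\title[On positivity in quantum cluster algebras]
{On positivity in skew-symmetrizable quantum cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{Da} B.~Davison proved that the cluster variables of a quantum
cluster algebra have Laurent coefficients in $\NN[q^{\pm 1/2}]$, provided
that the exchange matrix is skew-symmetric. The same is conjectured for
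skew-symmetrizable matrices. Here the method which works at $q=1$ breaks
down, since quantum theta functions have negative coefficients already
in rank two.

We prove the conjecture for every exchange matrix obtained from a
skew-symmetric integer matrix by multiplying its rows by positive
integers. There is no condition on these integers, on the rank or on
oriented cycles, and every skew-symmetrizable matrix has a multiple of
this form. For the same matrices we construct a bar-invariant
topological basis which contains all cluster monomials and has positive
structure constants. The conjecture for the remaining matrices is not
proved here.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The combinatorics}\label{SS:comb}
Let $I$ be a finite set, let $B=(b_{ij})_{i,j\in I}$ be an integer
matrix and let $d_i$ be positive integers with $d_ib_{ij}=-d_jb_{ji}$.
For $c,c',g\in\ZZ^I$ we put
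\[
\la c,g\ra=\sum_{i\in I}d_ic_ig_i,\qquad \omega(c,c')=\la c,Bc'\ra .
\]
The form $\omega$ is skew-symmetric. We write $e_i$ for the standard
basis vectors, $[x]_+=\max(x,0)$ and $v=q^{1/2}$.

Let us call $B$ \emph{divisible} if
\begin{equation}\label{E:div}
b_{ij}=m_is_{ij},
\end{equation}
where the $m_i$ are positive integers and $S=(s_{ij})$ is a
skew-symmetric integer matrix. Matrix mutation preserves the
skew-symmetrizer $\operatorname{diag}(1/m_i)$, and it preserves the
divisibility of the $i$-th row by $m_i$. Hence all mutations of a
divisible matrix are divisible.

\subsection{The quantum torus $\TT$}\label{SS:torus}
We follow \cite{BZ}. Let $J\supset I$ be a finite set and let $M=\ZZ^J$.
Extend $B$ to an integer matrix $(b_{ij})_{i\in J,j\in I}$, viewed as a
map $\beta:\ZZ^I\to M$, and let $\Lambda$ be a skew-symmetric integral
form on $M$ such that
\begin{equation}\label{E:compat}
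\Lambda(\beta(c),g)=\la c,g\ra\qquad (c\in\ZZ^I,\ g\in M).
\end{equation}
Here and below, a vector of $M$ standing in the place of a vector of
$\ZZ^I$ is to be restricted to $I$. By \eqref{E:compat} the map $\beta$
is injective.

Let $\TT$ be the $\ZZ[v^{\pm1}]$-algebra with basis $X^g$ $(g\in M)$ and
product $X^gX^h=v^{\Lambda(g,h)}X^{g+h}$. Every finite sequence $\bfk$
of elements of $I$ determines a quantum seed. It consists of the mutated
matrix $(b_{ij}^\bfk)$ and of normalized monomials $X_\bfk^a$ $(a\in M)$
in the skew field of fractions of $\TT$, with $X_\emptyset^a=X^a$. When
$k$ is appended to $\bfk$, the variables $X_\bfk^{e_i}$ with $i\ne k$
are kept, and $X_\bfk^{e_k}$ is replaced by
\begin{equation}\label{E:exch}
X_\bfk^{-e_k+\sum_i[b^\bfk_{ik}]_+e_i}+
X_\bfk^{-e_k+\sum_i[-b^\bfk_{ik}]_+e_i}.
\end{equation}
The elements $X_\bfk^a$ with $a_i\ge0$ for all $i\in I$ are the
\emph{cluster monomials}. They generate the quantum cluster algebra
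$\mathcal A$. By the quantum Laurent phenomenon of \cite{BZ},
$\mathcal A$ lies in the algebra $\mathcal U\subset\TT$ of elements which
are Laurent polynomials in every seed.

\subsection{The main result}
The positivity conjecture of S.~Fomin and A.~Zelevinsky \cite{FZ1} was
proved at $v=1$ in \cite{LS} for skew-symmetric $B$ and in \cite{GHKK}
in general. Its quantum form says that the Laurent coefficients of
cluster monomials lie in $\Nv$. For skew-symmetric $B$ this is the
theorem of \cite{Da}, the acyclic case being due to \cite{KQ}. For other
$B$ the published results of which we are aware concern special
families, such as rank two (\cite{Ru}) and orbifolds (\cite{Hu}).

\begin{Thm}\label{T:main}
Let $B$ be divisible. Then for any $J$, $\beta$ and $\Lambda$ as above,
the Laurent expansion of every cluster monomial in every seed has
coefficients in $\Nv$.
\end{Thm}

\noindent{\bf Remark.}\quad
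The proof gives an explicit formula (Theorem~\ref{T:reform}). It writes
each coefficient as a sum of powers of $v$ times Laurent coefficients of
one cluster monomial for a larger, skew-symmetric matrix.

\begin{Cor}\label{C:cases}
Quantum positivity holds for the following exchange matrices:
\begin{enumerate}
\item $LB$, where $B$ is any skew-symmetrizable matrix and $L$ is any
common multiple of its symmetrizers $d_i$;
\item any $B$ such that $b_{ij}m_j=-b_{ji}m_i$ for positive integers
$m_i$ with $\gcd(m_i,m_j)=1$ whenever $b_{ij}\neq0$.
\end{enumerate}
\end{Cor}

Indeed, in the first case $Lb_{ij}=(L/d_i)(d_ib_{ij})$, and in the second
case $m_i$ divides $b_{ij}$.

\medskip

We also prove the strong form of positivity, which for skew-symmetric
$B$ is due to Davison and T.~Mandel \cite{DM}. Let $\widehat\TT$ be the
algebra of formal series in the $X^g$ over $\QQ((v))$ whose support lies
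in a finite union of translates of $\beta(\NN^I)$.

\begin{Thm}\label{T:basis}
Let $B$ be divisible. Then there are elements
\[
\xi_g=\sum_{c\in\NN^I}\xi_{g,c}\,X^{g+\beta(c)}\in\widehat\TT
\qquad(g\in M),
\]
with $\xi_{g,0}=1$ and with the following properties:
\begin{enumerate}
\item each $\xi_{g,c}$ lies in $\Nv$ and is invariant under
$v\mapsto v^{-1}$;
\item every cluster monomial is one of the $\xi_g$;
\item $\xi_g\xi_h=\sum_{c\in\NN^I}\alpha_{g,h}^c\,\xi_{g+h+\beta(c)}$
with $\alpha_{g,h}^c\in\Nv$;
\item if $\xi_g\in\TT$, then $\xi_g$ is a Laurent polynomial with
coefficients in $\Nv$ in every seed.
\end{enumerate}
\end{Thm}

The $\xi_g$ are linearly independent, since they have distinct leading
terms. No cancellation is possible in (3), so if $\xi_g,\xi_h\in\TT$,
then the sum there is finite and all its terms lie in $\TT$. This gives

\begin{Cor}
Let $B$ be divisible. Those $\xi_g$ which lie in $\TT$ form a basis, with
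structure constants in $\Nv$, of an algebra lying between $\mathcal A$
and $\mathcal U$. If $\mathcal A=\mathcal U$, they form a basis of
$\mathcal A$.
\end{Cor}

\noindent{\bf Remark.}\quad
The $\xi_g$ are in general not the quantum theta functions of $B$. The
matrix $\left(\begin{smallmatrix}0&2\\-3&0\end{smallmatrix}\right)$ is
divisible, while its quantum greedy elements and theta functions are
not all positive (cf. \cite{LLRZ}, \cite{CFM}, \cite{Na}).

\medskip

\noindent{\bf Remark.}\quad
Our proof splits the vertex $i$ into $m_i$ identical copies. At $v=1$
this is a familiar device: it is an unfolding in the sense of \cite{FST},
and it is close to the change of lattice in \cite{GHKK}. Products of a
diagonal and a skew-symmetric matrix were singled out in \cite{De}. The
factorization \eqref{E:fission} of the quantum dilogarithm is also well
known (cf. \cite{Na}). The difficulty is that a cluster variable at the
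vertex $i$ has only a fractional pairing with each copy of $i$. We get
around it by pairing the variable with the copies unequally, and by
absorbing the error in a permutation of the copies; see
\eqref{E:rotate} and Lemma~\ref{L:chamber}.

\section{Proof of Theorem \ref{T:main}}

\subsection{Digression on the quantum dilogarithm}\label{SS:dilog}
In this subsection $B$ is arbitrary. We recall how to describe cluster
monomials in terms of $B$ and the $d_i$ alone (cf. \cite{FG}, \cite{Ke},
\cite{KN}, \cite{Tr}).

Let $\bA$ be the algebra of formal series over $\QQ((v))$ in symbols
$y^c$ $(c\in\NN^I)$, with $y^cy^{c'}=v^{\omega(c,c')}y^{c+c'}$. We embed
it in $\widehat\TT$ by $y^c\mapsto X^{\beta(c)}$. For $g\in\ZZ^I$ let
$\tau_g$ be the automorphism $y^c\mapsto v^{2\la c,g\ra}y^c$ of $\bA$.
By \eqref{E:compat},
\begin{equation}\label{E:tau}
FX^g=X^g\,\tau_g(F)\qquad(F\in\bA,\ g\in M).
\end{equation}
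For a positive integer $d$ put
\[
\Psi_d(z)=\prod_{l\ge0}\bigl(1+v^{d(2l+1)}z\bigr).
\]
Then $\Psi_d(z)=(1+v^dz)\Psi_d(v^{2d}z)$. Sorting the factors by the
residue of $l$ modulo $m$, we get
\begin{equation}\label{E:fission}
\Psi_d(z)=\prod_{a=1}^m\Psi_{md}\bigl(v^{d(2a-1-m)}z\bigr).
\end{equation}

To a sequence $\bfk$ we attach vectors $c_j=c_j^\bfk\in\ZZ^I$ $(j\in I)$
and an invertible element $\Phi_\bfk\in\bA$. We start from $c_j=e_j$ and
$\Phi_\emptyset=1$. When $k$ is appended to $\bfk$, we choose the sign
$\eps$ for which $\eps c_k\in\NN^I$ and set
\begin{equation}\label{E:rec}
\begin{gathered}
c_k'=-c_k,\qquad
c_j'=c_j+\frac{[\eps\,\omega(c_k,c_j)]_+}{d_k}\,c_k\quad(j\ne k),\\
\Phi'=\Phi_\bfk\,\Psi_{d_k}(y^{\eps c_k})^{\eps}.
\end{gathered}
\end{equation}
One has $\omega(c_i,c_j)=d_ib_{ij}^\bfk$, and the $c_j$ are the
$c$-vectors of \cite{FZ4}. The sign $\eps$ exists and is unique because
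$c$-vectors are non-zero and sign-coherent (\cite{GHKK}). By induction on
the length of $\bfk$,
\begin{equation}\label{E:integral}
\la c_j,g\ra\in d_j\ZZ\qquad\text{for all } g\in\ZZ^I.
\end{equation}
Indeed, \eqref{E:integral} implies that
$\omega(c_k,c_j)=-\la c_j,Bc_k\ra$ lies in $d_j\ZZ$, so it is preserved
by \eqref{E:rec}. Finally, put
\begin{gather*}
C_\bfk=\{g\in\ZZ^I\mid \la c_j,g\ra\ge0\text{ for all }j\in I\},\\
F_{\bfk,g}=\tau_g(\Phi_\bfk)\,\Phi_\bfk^{-1}.
\end{gather*}

\begin{Lem}\label{L:monomials}
The cluster monomials of the seed $\bfk$ are exactly the elements
$\Phi_\bfk X^g\Phi_\bfk^{-1}=X^gF_{\bfk,g}$, where $g\in M$ and
$g|_I\in C_\bfk$.
\end{Lem}

\begin{proof}
We show by induction that $M$ has a basis $(f_i)_{i\in J}$ with
\[
X_\bfk^{e_i}=\Phi_\bfk X^{f_i}\Phi_\bfk^{-1},\qquad
\beta(c_j)=\sum_{i\in J}b_{ij}^\bfk f_i,\qquad
\la c_j,f_i\ra=d_j\delta_{ij}.
\]
This implies the lemma, since the coordinate of $g$ at $f_j$ is
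$\la c_j,g\ra/d_j$ for $j\in I$.

Start from $f_i=e_i$. When $k$ is appended, keep $f_i$ for $i\neq k$ and
put
\[
f_k'=-f_k+\sum_i[-\eps b_{ik}^\bfk]_+f_i .
\]
The second identity is preserved because matrix mutation changes the
signs in row and column $k$ and replaces every other entry $b_{ij}$ by
$b_{ij}+[-\eps b_{ik}]_+b_{kj}+b_{ik}[\eps b_{kj}]_+$. The third is
preserved because
$d_j[-\eps b^\bfk_{jk}]_+=d_k[\eps b^\bfk_{kj}]_+$.

Let $\psi=\Psi_{d_k}(y^{\eps c_k})^\eps$. It commutes with $X^{f_i}$ for
$i\neq k$. Since $\la c_k,f_k'\ra=-d_k$, formula \eqref{E:tau} gives
\[
\psi X^{f_k'}\psi^{-1}=X^{f_k'}\bigl(1+v^{-\eps d_k}y^{\eps c_k}\bigr)
=X^{f_k'}+X^{f_k'+\eps\beta(c_k)} .
\]
The exponents on the right are $-f_k+\sum_i[\mp\eps b_{ik}^\bfk]_+f_i$.
Therefore $\Phi'X^{f_k'}\Phi'^{-1}$ and the element \eqref{E:exch} of
$\TT$ have the same product with $X_\bfk^{e_k}$. They are equal, because
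$X_\bfk^{e_k}$ is invertible in $\widehat\TT$.
\end{proof}

In this language the theorem of \cite{Da} reads as follows.

\begin{Thm}\label{T:davison}
If $B$ is skew-symmetric and $g\in C_\bfk$, then $F_{\bfk,g}$ is a
polynomial with coefficients in $\Nv$.
\end{Thm}

If all $d_i=1$, one applies Lemma~\ref{L:monomials} to the quantum seed
with principal coefficients. For any skew-symmetric $B$ the $d_i$ are
constant on each connected component of $B$, and $F_{\bfk,g}$ is a
product over the components. So the general case follows by replacing
$v$ with $v^{d_i}$ in each factor.

\subsection{A reformulation of Theorem \ref{T:main}}\label{SS:split}
Assume that $b_{ij}=m_is_{ij}$ with positive integers $m_i$ and an
integer matrix $S$. For the moment $S$ need not be skew-symmetric. Put
\begin{gather*}
\wt I=\{(i,a)\mid i\in I,\ 1\le a\le m_i\},\\
\wt b_{(i,a),(j,b)}=s_{ij},\qquad \wt d_{i,a}=m_id_i .
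\end{gather*}
Let $p:\ZZ^{\wt I}\to\ZZ^I$ send $e_{i,a}$ to $e_i$. Since
$m_id_is_{ij}=d_ib_{ij}$, the matrix $\wt B$ is skew-symmetrized by the
$\wt d_{i,a}$, and its form is
\begin{equation}\label{E:pullback}
\wt\omega(c,c')=\omega(p(c),p(c')).
\end{equation}
We mark with a tilde the objects attached to $\wt B$ in \ref{SS:dilog}.
Given $\bfk$, let $\wt\bfk$ be the sequence obtained by replacing every
entry $k$ with $(k,1),\dots,(k,m_k)$.

The group $W=\prod_iS_{m_i}$ permutes $\wt I$ and preserves $\wt B$ and
the $\wt d_{i,a}$. Hence it acts on $\ZZ^{\wt I}$ and on $\wt\bA$. Define
a linear form $\rho$ on $\ZZ^{\wt I}$ by
\[
\rho(e_{i,a})=d_i(2a-1-m_i).
\]
It vanishes on $W$-invariant vectors. By \eqref{E:pullback} we have a
continuous homomorphism of algebras
\[
\pi:\wt\bA\to\bA,\qquad \pi(y^c)=v^{\rho(c)}y^{p(c)} .
\]
The fibers of $p$ on $\NN^{\wt I}$ are finite, so $\pi$ preserves the
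property of having coefficients in $\Nv$.

For $g\in\ZZ^I$ and $(i,a)\in\wt I$ let $\wt g_{i,a}$ be the unique
integer such that
\begin{equation}\label{E:lift}
a^g:=a+m_i\,\wt g_{i,a}-g_i\quad\text{lies in }\{1,\dots,m_i\}.
\end{equation}
The map $w_g:(i,a)\mapsto(i,a^g)$ rotates the copies of each vertex, so
it is an element of $W$. Summing \eqref{E:lift} over $a$, and comparing
it for two values of $a$, we find
\begin{equation}\label{E:balanced}
\sum_a\wt g_{i,a}=g_i,\qquad |\wt g_{i,a}-\wt g_{i,b}|\le1 .
\end{equation}
Thus the vector $\wt g\in\ZZ^{\wt I}$ distributes each $g_i$ among the
copies of $i$ as evenly as possible.

\begin{Thm}\label{T:reform}
Let $g\in C_\bfk$. Then $\wt g\in\wt C_{\wt\bfk}$ and
\[
F_{\bfk,g}=\pi\bigl(\wt F_{\wt\bfk,\wt g}\bigr).
\]
\end{Thm}

This implies Theorem~\ref{T:main}. If $S$ is skew-symmetric, then so is
$\wt B$. By Theorem~\ref{T:davison} and Lemma~\ref{L:monomials}, all
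cluster monomials then have coefficients in $\Nv$ in the initial seed,
and by \ref{SS:comb} any seed may serve as the initial one.

The first assertion of Theorem~\ref{T:reform} is Lemma~\ref{L:chamber}
below, and the second is proved in \ref{SS:end}. We begin with the
$c$-vectors $\wt c_{j,a}$ of the sequence $\wt\bfk$.

\begin{Lem}\label{L:cvectors}
For every $j\in I$ there are a sign $\sigma_j$ and a $W$-invariant vector
$\kappa_j\in\ZZ^{\wt I}$ such that for all $a$
\[
\wt c_{j,a}=\kappa_j+\sigma_je_{j,a},\qquad p(\wt c_{j,a})=c_j .
\]
Moreover, $\wt\Phi_{\wt\bfk}$ is $W$-invariant and
$\pi(\wt\Phi_{\wt\bfk})=\Phi_\bfk$.
\end{Lem}

\begin{proof}
For the empty sequence take $\kappa_j=0$ and $\sigma_j=1$. Assume the
lemma for $\bfk$ and append $k$. Let $\eps$ be the sign of $c_k$. Each
$\wt c_{k,a}$ is sign-coherent and is mapped to $c_k$ by $p$, so its sign
is also $\eps$. By \eqref{E:pullback},
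\[
\wt\omega(\wt c_{k,a},\wt c_{k,b})=0,\qquad
\wt\omega(\wt c_{k,a},\wt c_{j,b})=\omega(c_k,c_j).
\]
The first equality shows that the mutation at $(k,a)$ does not change
the vectors attached to the other copies of $k$, nor the pairings of
these vectors with the remaining ones. So after all $m_k$ mutations we
have $\wt c_{k,a}'=-\wt c_{k,a}$ and
\[
\wt c_{j,b}'=\wt c_{j,b}+
\frac{[\eps\,\omega(c_k,c_j)]_+}{m_kd_k}\sum_{a=1}^{m_k}\wt c_{k,a}
\qquad(j\ne k).
\]
The vector $\sum_a\wt c_{k,a}$ is $W$-invariant and $p$ maps it to
$m_kc_k$. Comparing with \eqref{E:rec}, we obtain the first assertion for
the new sequence.

In the same steps $\wt\Phi_{\wt\bfk}$ is multiplied on the right by
$P^\eps$, where
\[
P=\prod_{a=1}^{m_k}\Psi_{m_kd_k}\bigl(y^{\eps\wt c_{k,a}}\bigr).
\]
The factors commute and are permuted by $W$, so $P$ is $W$-invariant.
Since $\rho(\kappa_k)=0$, we have
$\rho(\eps\wt c_{k,a})=\eps\sigma_kd_k(2a-1-m_k)$. The set of the numbers
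$2a-1-m_k$ is stable under negation, and \eqref{E:fission} yields
$\pi(P)=\Psi_{d_k}(y^{\eps c_k})$.
\end{proof}

\begin{Lem}\label{L:chamber}
If $g\in C_\bfk$, then $\wt g\in\wt C_{\wt\bfk}$.
\end{Lem}

\begin{proof}
Fix $j\in I$ and consider the numbers
\[
n_a=\frac{\la\wt c_{j,a},\wt g\ra}{m_jd_j}\qquad(1\le a\le m_j).
\]
They are integers, by \eqref{E:integral} applied to $\wt B$. By
Lemma~\ref{L:cvectors} we have
$n_a-n_b=\sigma_j(\wt g_{j,a}-\wt g_{j,b})$, so any two of them differ by
at most $1$.

The vector $z=\sum_a\wt c_{j,a}$ is $W$-invariant and $p(z)=m_jc_j$.
Hence $z_{i,b}=m_j(c_j)_i/m_i$, and \eqref{E:balanced} gives
\[
\la z,\wt g\ra=\sum_im_jd_i(c_j)_i\sum_b\wt g_{i,b}=m_j\la c_j,g\ra\ge0 .
\]
Thus $\sum_an_a\ge0$. If one of the $n_a$ were negative, none of the
others could be positive, and the sum would be negative.
\end{proof}

\subsection{}\label{SS:end}
To finish the proof of Theorem~\ref{T:reform}, we compare $\tau_{\wt g}$
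with $\tau_g$. By \eqref{E:lift},
\begin{equation}\label{E:rho}
\rho(e_{i,a})+2m_id_i\,\wt g_{i,a}=\rho(w_ge_{i,a})+2d_ig_i .
\end{equation}
In other words,
\begin{equation}\label{E:rotate}
\pi\circ\tau_{\wt g}=\tau_g\circ\pi\circ w_g .
\end{equation}
By Lemma~\ref{L:cvectors} the permutation $w_g$ fixes
$\wt\Phi_{\wt\bfk}$. Therefore
\begin{equation}\label{E:Phi}
\pi\bigl(\tau_{\wt g}(\wt\Phi_{\wt\bfk})\bigr)=\tau_g(\Phi_\bfk),
\end{equation}
and
$\pi(\wt F_{\wt\bfk,\wt g})=\tau_g(\Phi_\bfk)\Phi_\bfk^{-1}=F_{\bfk,g}$.
\qed

\medskip

\noindent{\bf Remark.}\quad
Theorem~\ref{T:reform} applies to any $B$, with $m_i$ the greatest common
divisor of the $i$-th row (and $m_i=1$ for a zero row). It thus reduces
the general conjecture to matrices whose non-zero rows are primitive
vectors. For such a matrix which is not skew-symmetric our method gives
nothing.

\section{Proof of Theorem \ref{T:basis}}

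\subsection{Digression on theta functions}
We need the following form of the main result of \cite{DM}.

\begin{Thm}\label{T:DM}
Let $B$ be skew-symmetric. There are series
$\Theta_g=\sum_c\theta_{g,c}\,y^c\in\bA$ $(g\in\ZZ^I)$ with
$\theta_{g,0}=1$ such that:
\begin{enumerate}
\item[(a)] $v^{-\la c,g\ra}\theta_{g,c}$ lies in $\Nv$ and is invariant
under $v\mapsto v^{-1}$;
\item[(b)] $\Theta_g=F_{\bfk,g}$ whenever $g\in C_\bfk$;
\item[(c)] $\tau_h(\Theta_g)\Theta_h=\sum_c\alpha_c\,y^c\,\Theta_{g+h+Bc}$
with $\alpha_c\in\Nv$;
\item[(d)] for every $\bfk$ the series
$\tau_g(\Phi_\bfk)^{-1}\Theta_g\Phi_\bfk$ has coefficients in $\Nv$, and
it is a polynomial if $\Theta_g$ is one;
\item[(e)] $w(\Theta_g)=\Theta_{wg}$ for every permutation $w$ of $I$
preserving $B$ and the $d_i$.
\end{enumerate}
\end{Thm}

As in Theorem~\ref{T:davison}, one may assume that all $d_i=1$ and use
principal coefficients. Then $X^g\Theta_g$ is the expansion of the
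quantum theta function $\vartheta_g$ in the initial chamber. The series
$\Theta_g$ depends only on $g|_I$, since the frozen coordinates of $g$ do
not affect the bending of broken lines. In the terminology of \cite{DM},
(a)--(d) say that theta functions are bar-invariant, include the cluster
monomials, and are strongly and universally positive. Given positivity,
the finiteness in (d) can be tested at $v=1$, where it is proved in
\cite{GHKK}. Property (e) holds because the consistent scattering diagram
is determined, up to equivalence, by its initial walls.

\subsection{The construction of $\xi_g$}
Let $B$ be divisible. We keep the notation of \ref{SS:split}, apply
Theorem~\ref{T:DM} to $\wt B$, and set
\[
\xi_g=X^g\,\pi(\Theta_{\wt g})\qquad(g\in M).
\]
The coefficients of $\xi_g$ lie in $\Nv$ by (a), and $\xi_{g,0}=1$.
Property (2) follows from (b), Theorem~\ref{T:reform} and
Lemma~\ref{L:monomials}.

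Suppose that $\xi_g\in\TT$. No terms cancel under $\pi$, so
$\Theta_{\wt g}$ is a polynomial. By \eqref{E:tau} and \eqref{E:Phi},
\[
\Phi_\bfk^{-1}\xi_g\Phi_\bfk=
X^g\,\pi\bigl(\tau_{\wt g}(\wt\Phi_{\wt\bfk})^{-1}\,
\Theta_{\wt g}\,\wt\Phi_{\wt\bfk}\bigr).
\]
By (d) this is a Laurent polynomial with coefficients in $\Nv$. Written
in the basis $(f_i)$ from the proof of Lemma~\ref{L:monomials}, it is the
expansion of $\xi_g$ in the seed $\bfk$. This proves (4). The next two
lemmas give (1) and (3).

\begin{Lem}
The coefficients $\xi_{g,c}$ are invariant under $v\mapsto v^{-1}$.
\end{Lem}

\begin{proof}
For $u\in\NN^{\wt I}$ put
$\theta'_u=v^{-\la u,\wt g\ra}\theta_{\wt g,u}$, which is invariant under
$v\mapsto v^{-1}$ by (a). Since
$X^gy^c=v^{-\la c,g\ra}X^{g+\beta(c)}$, we have
\[
\xi_{g,c}=\sum_{p(u)=c}\theta'_u\,v^{\lambda(u)},\qquad
\lambda(u)=\rho(u)+\la u,\wt g\ra-\la p(u),g\ra .
\]
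By \eqref{E:rho}, $\lambda(e_{i,a})=d_i(a+a^g-1-m_i)$.

Let $\iota\in W$ send $(i,a)$ to $(i,b)$, where $b=m_i+1-a^g$. Then
\[
b+m_i\wt g_{i,a}-g_i=m_i+1-a ,
\]
so \eqref{E:lift} gives $\wt g_{i,b}=\wt g_{i,a}$ and $b^g=m_i+1-a$. Thus
$\iota\wt g=\wt g$ and $\lambda\circ\iota=-\lambda$. By (e) we have
$\theta'_{\iota u}=\theta'_u$. Hence $v\mapsto v^{-1}$ takes the term of
the sum indexed by $u$ to the term indexed by $\iota u$.
\end{proof}

\begin{Lem}
The structure constants of the family $(\xi_g)$ lie in $\Nv$.
\end{Lem}

\begin{proof}
Applying \eqref{E:lift} first to $h$ and then to $g$, we see that the
lift of $g+h$ has the coordinates $\wt h_{i,a}+\wt g_{i,a^h}$. So this
lift equals $w_h^{-1}\wt g+\wt h$. Further, for $u\in\ZZ^{\wt I}$ we have
$(Bp(u))_i=m_i(\wt Bu)_{i,a}$ for all $a$. Hence
\begin{equation}\label{E:sum}
w_h^{-1}\wt g+\wt h+\wt Bu\quad\text{is the lift of}\quad g+h+Bp(u).
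\end{equation}
Now \eqref{E:tau}, \eqref{E:rotate}, (e) and (c) give
\begin{align*}
\xi_g\xi_h
&=X^gX^h\,\tau_h\bigl(\pi(\Theta_{\wt g})\bigr)\,\pi(\Theta_{\wt h})\\
&=X^gX^h\,\pi\bigl(\tau_{\wt h}(\Theta_{w_h^{-1}\wt g})\,
\Theta_{\wt h}\bigr)\\
&=\sum_{u\in\NN^{\wt I}}\alpha_u\,v^{\rho(u)}\,X^gX^hy^{p(u)}\,
\pi\bigl(\Theta_{w_h^{-1}\wt g+\wt h+\wt Bu}\bigr)
\end{align*}
with $\alpha_u\in\Nv$. By \eqref{E:sum}, the term indexed by $u$ is a
power of $v$ times $\alpha_u\,\xi_{g+h+\beta(p(u))}$. Only finitely many
$u$ have a given image $p(u)$, and the lemma follows.
\end{proof}

\end{document}
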